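\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}_0}
\newcommand{\X}{\mathcal{X}_\lambda}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Waves with Lipschitz coefficients]{Strichartz estimates without loss for Lipschitz coefficients and attractors for the quintic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove scale invariant Strichartz estimates for wave equations whose coefficients are only Lipschitz in time and space, on bounded Lipschitz domains with the Dirichlet condition. In dimensions $2\le n\le4$ the $L^p(L^q)$ estimate holds for $p\ge4$ and $\frac3p+\frac{n-1}q<\frac{n-1}2$, and the last condition is optimal up to the case of equality. The proof uses a bilinear virial identity and no parametrix. In three dimensions we deduce that the defocusing quintic equation with Lipschitz coefficients is globally well posed for all data of finite energy, and that its Strichartz norm is controlled by the energy. For the weakly damped equation with a time-dependent quintic nonlinearity we obtain uniform, cocycle and pullback attractors and their upper semicontinuity.
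\end{abstract}
\maketitle

\section{Introduction.}
This paper concerns the wave equation in a rough medium,
\begin{equation}\label{eq:lin}
u_{tt}-\dv(A(t,x)\nabla u)=h\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0,
\end{equation}
and the long time behavior of its weakly damped semilinear version
\begin{equation}\label{eq:damped}
u_{tt}+u_t-\dv(A(x)\nabla u)=f_\varepsilon(t,u)\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0.
\end{equation}
The matrix $A$ and the boundary of the bounded domain $\Omega$ are merely Lipschitz. In \eqref{eq:damped} the dimension is three and $f_\varepsilon$ has the critical, quintic, growth.

Up to the cubic growth, the attractor theory for \eqref{eq:damped} rests on energy estimates, see Arrieta, Carvalho and Hale \cite{ACH}. The theory for faster growth rests on Strichartz estimates, which were proved on smooth domains by Burq, Lebeau and Planchon \cite{BLP} and by Blair, Smith and Sogge \cite{BSS}. With their help Kalantarov, Savostianov and Zelik \cite{KSZ} constructed the global attractor of the autonomous quintic equation. Savostianov and Zelik \cite{SZ} treated non-autonomous forcing on the torus, and identified the bound of the Strichartz norm by the energy as the missing ingredient on domains. Our starting point is the work of Bana\'skiewicz and Kalita \cite{BK}, who studied the attractors of \eqref{eq:damped} for $A=I$, smooth $\Omega$ and subquintic $f_\varepsilon$, and asked about the quintic case.

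Unlike energy estimates, Strichartz estimates are sensitive to the regularity of the medium. Smith \cite{Sm} and Tataru \cite{Ta} proved them for $C^{1,1}$ coefficients. For Lipschitz coefficients the $L^p(L^q)$ estimates of \cite{Ta} lose $\frac1{3p}$ derivatives, and for sharp admissible exponents this loss cannot be avoided, by the examples of Smith and Tataru \cite{ST}. An estimate with any loss is insufficient for a critical equation. Accordingly, the theory of the quintic equation with variable coefficients, see Ibrahim and Majdoub \cite{IM}, has required more regular media. Estimates without loss are known for Lipschitz metrics of special structure, such as the double of a smooth manifold with boundary \cite{BSS} and the coefficients considered by Frey and Mesfun \cite{FM}. For general Lipschitz metrics the closest results that we know are those of Koch, Smith and Tataru \cite{KST1,KST2}, who removed the loss from the $L^q$ bounds of spectral clusters for large $q$.

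We show that no structure is needed once the exponents are far enough from the sharp admissible line. Our main result, Theorem \ref{thm:str}, gives the scale invariant estimate for \eqref{eq:lin} in $\R^n$, $n\ge2$, whenever
\begin{equation}\label{eq:range}
4\le p<\infty,\quad 2<q<\infty,\qquad \frac3p+\frac{n-1}q<\frac{n-1}2,\qquad \frac1p+\frac1q<\frac12 .
\end{equation}
For $n\le4$ the last inequality follows from the preceding one, which is necessary up to the case of equality by Proposition \ref{prop:sharp}. For $p\ge4$, and apart from the cases of equality, \eqref{eq:range} is the range obtained in \cite{BSS} for smooth coefficients and smooth boundaries. For $n=3$ it contains the estimate
\begin{equation}\label{eq:412}
\|u\|_{L^4(0,T;L^{12})}\le C\big(\|(u,u_t)(0)\|_{H^1_0\times L^2}+\|h\|_{L^1(0,T;L^2)}\big).
\end{equation}
From it we derive Theorem \ref{thm:quintic}: the defocusing quintic equation with Lipschitz $A(t,x)$ is globally well posed, with a bound of the Strichartz norm by the energy. Theorem \ref{thm:attr} then carries the existence and convergence results of \cite{BK} over to the quintic growth and to Lipschitz media.

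The argument starts from the observation that a Lipschitz medium and a Lipschitz wall exert on the wave a total force bounded by its energy. Hence two portions of the wave can cross each other at an angle $\alpha$ only $O(1/\alpha)$ times. We express this by a bilinear virial identity. The model is the identity of Planchon and Vega \cite{PV} for the Schr\"odinger equation, from which we take the integration over hyperplanes and the treatment of the boundary term. Interaction functionals originate in \cite{CKSTT}, and one built on the wave energy density was used by Dodson \cite{Do}. Two new difficulties arise. First, for waves the identity contains a term without a sign. We show that in a narrow frequency band this term is a square, up to an error which can be absorbed. Second, the identity controls only a null form, which vanishes on plane waves. A stopping time argument converts this information into an $L^q$ bound. The nonlinear part combines the cone identity of Shatah and Struwe \cite{SS} and the boundary estimate of \cite{BLP} with a count of concentration points in the spirit of Nakanishi \cite{Na} and Tao \cite{Tao}.

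We do not settle the cases of equality in \eqref{eq:range}, nor the exponents $p<4$, which are relevant for $n\ge3$. The additional regularity of attractors is not studied here.

Sections \ref{sec:pre} and \ref{sec:ass} contain the notation and the assumptions. The linear estimates are proved in Section \ref{sec:lin}, the quintic equation is solved in Section \ref{sec:non}, and the attractors are constructed in Section \ref{sec:attr}. The Appendix collects some standard tools.

\section{Preliminaries.}\label{sec:pre}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. \emph{All functions on $\Omega$ are extended by zero to $\R^n$.} We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2$, and $\E=H^1_0(\Omega)\times L^2(\Omega)$. We identify $\mathbb C$ with $\R^2$, so that $z\cdot z'=\operatorname{Re}(\bar zz')$. We fix a smooth radial $\eta\ge0$ with integral one, supported in the unit ball, and put $\eta_r=r^{-n}\eta(\cdot/r)$. The letters $C,c$ denote positive constants which may change between occurrences.

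The regularity of $\partial\Omega$ enters only through the following result of Ne\v cas and Verchota, see \cite[Theorem 1.12]{Ve}.

\begin{lemma}\label{lem:necas}
There exist smooth domains $\Omega_j\subset\Omega$, with outer unit normals $\nu_j$, and a field $X\in C_c^\infty(\R^n;\R^n)$ such that $X\cdot\nu_j\ge1$ on $\partial\Omega_j$ for all $j$, and every compact subset of $\Omega$ lies in $\Omega_j$ for large $j$.
\end{lemma}

\section{Problem definition and assumptions.}\label{sec:ass}
The following condition is assumed throughout.
\begin{itemize}
\item[(H1)] The real symmetric matrices $A(t,x)$, $(t,x)\in\R\times\R^n$, satisfy $K_0^{-1}I\le A\le K_0I$, and $A$ is Lipschitz in $(t,x)$ with the constant $K_0$.
\end{itemize}
Let $L(t)=-\dv(A(t)\nabla\,\cdot\,)$ with the Dirichlet condition and let $\Lambda(t)=L(t)^{1/2}$. For data in $\E$ and $h\in L^1(0,T;L^2)$ the classical energy method, cf. \cite[Chapter 3]{LM}, gives a unique weak solution of \eqref{eq:lin} with $(u,u_t)\in L^\infty(0,T;\E)$. It is continuous in $\E$ and satisfies
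\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\big(\|u_t\|^2+(A\nabla u,\nabla u)\big)=(h,u_t)+\frac12(A_t\nabla u,\nabla u).
\end{equation}

For \eqref{eq:damped} we take $n=3$, put $F_0(u)=\int_0^uf_0$, and assume the following.
\begin{itemize}
\item[(H2)] $f_0\in C^1(\R)$. For $\varepsilon\in(0,1]$ the functions $f_\varepsilon$ and $\partial_uf_\varepsilon$ are uniformly continuous on each set $\R\times[-R,R]$. Moreover $|\partial_uf_\varepsilon|\le C(1+u^4)$ uniformly in $t$ and $\varepsilon\in[0,1]$.
\item[(H3)] $|f_\varepsilon(t,u)-f_0(u)|\le C$, and $\sup_t|f_\varepsilon(t,u)-f_0(u)|\to0$ as $\varepsilon\to0$ for every $u$.
\item[(H4)] $F_0(u)\le C-cu^6$ and $uf_0(u)-4F_0(u)\le C$.
\end{itemize}
Conditions (H2) and (H3) are those of \cite{BK} with the quintic growth allowed. Condition (H4) holds for every polynomial of degree five with a negative leading coefficient. The hull $\mathcal H(f_\varepsilon)$ is the closure of the set of translates $\theta_tf_\varepsilon=f_\varepsilon(t+\cdot,\cdot)$ in $C(\R;C^1(\R))$, with the topology of locally uniform convergence. It is compact by the Arzel\`a--Ascoli theorem, and its elements inherit the bounds in (H2) and (H3).

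\begin{definition}
A weak solution of a semilinear wave equation in dimension three is a \emph{Shatah--Struwe solution} if $(u,u_t)\in L^\infty(I;\E)$ and $u\in L^4(I;L^{12})$ for all compact subintervals $I$ of its interval of existence.
\end{definition}
We will often use the inequality $\|u\|_{L^{10}}^5\le\|u\|_{L^6}\|u\|_{L^{12}}^4$. It shows that for such solutions a quintic nonlinearity belongs to $L^1(I;L^2)$, so the linear theory applies to them.

\section{Strichartz estimates for the linear problem.}\label{sec:lin}
\begin{theorem}\label{thm:str}
Assume \textup{(H1)} and \eqref{eq:range}, and let $\gamma=\frac n2-\frac nq-\frac1p$. The solution of \eqref{eq:lin} satisfies
\begin{equation}\label{eq:str}
\|\Lambda(t)^{1-\gamma}u\|_{L^p(0,T;L^q)}\le C\big(\|(u,u_t)(0)\|_{\E}+\|h\|_{L^1(0,T;L^2)}\big),
\end{equation}
where $C$ depends only on $\Omega,K_0,T,p,q$. In particular \eqref{eq:412} holds for $n=3$.
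\end{theorem}
If $A$ does not depend on time and $h=0$, then $\Lambda$ commutes with the equation, and \eqref{eq:str} takes the usual form $\|u\|_{L^p(L^q)}\le C(\|\Lambda^\gamma u(0)\|+\|\Lambda^{\gamma-1}u_t(0)\|)$.

\subsection{Approximation and local conservation laws.}
Denote
\[
e=\tfrac12(|u_t|^2+A\nabla u\cdot\nabla u),\qquad \ell=\tfrac12(|u_t|^2-A\nabla u\cdot\nabla u).
\]
\begin{lemma}\label{lem:laws}
For every solution of \eqref{eq:lin} there is a finite $\R^n$-valued measure $m$ with $|m|\le X\cdot m$ such that, in the sense of distributions on $(0,T)\times\R^n$,
\begin{align}
\partial_te-\dv(u_tA\nabla u)&=hu_t+\tfrac12A_t\nabla u\cdot\nabla u,\label{eq:e}\\
\partial_t(u_t\partial_ku)-\dv(\partial_ku\,A\nabla u)-\partial_k\ell&=h\,\partial_ku+\tfrac12(\partial_kA)\nabla u\cdot\nabla u+m_k.\label{eq:m}
\end{align}
\end{lemma}
\begin{proof}
If $\Omega$, $A$ and $u$ are smooth and $X\cdot\nu\ge1$, this is a direct computation, with
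\[
m=\tfrac12|\partial_\nu u|^2(A\nu\cdot\nu)\,\nu\,dS\,dt.
\]
Testing \eqref{eq:m} with $X$ bounds the mass of $m$ by the square of the right-hand side of \eqref{eq:str}.

In general, let first the data and $h$ be smooth and compactly supported in $\Omega$ and $(0,T)\times\Omega$. Let $A_j$ be mollifications of $A$, and let $u^j$ be the corresponding smooth solutions on $\Omega_j$. By the energy bound and uniqueness, $(u^j,u^j_t)(t)\to(u,u_t)(t)$ weakly in $\E$ for every $t$. Also $A_j\to A$ uniformly, and $\nabla_{t,x}A_j\to\nabla_{t,x}A$ boundedly almost everywhere. Subtracting the identities \eqref{eq:energy} and expanding the squares, we find that
\[
d(t)=\limsup_j\|(u^j-u,u^j_t-u_t)(t)\|_{\E}^2
\]
satisfies $d(t)\le C\int_0^td$. So $d=0$, and all quadratic terms converge in $L^1$. A subsequence of the measures converges weakly, and the inequality $|m|\le X\cdot m$ is preserved in the limit. One more approximation gives the result for general data.
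\end{proof}

The same approximation reduces Theorem \ref{thm:str} to the smooth case. Indeed, $L_j(t)^{-1}\to L(t)^{-1}$ strongly on $L^2$, and hence the same holds for the positive powers of these operators. Since $\gamma>0$, the functions $\Lambda_j^{1-\gamma}u^j(t)$ are bounded in $L^2$, so they converge weakly to $\Lambda^{1-\gamma}u(t)$. Then the Fatou lemma applies.

Until the end of the proof of Theorem \ref{thm:str} we therefore assume that $\Omega$ and $A$ are smooth and $X\cdot\nu\ge1$. The constants will depend on $\Omega$ and $A$ only through $K_0$ and $\|X\|_{C^1}$.

\subsection{Frequency localization.}
On the complex space $\E$ use the norms
\[
\|(u,v)\|_t^2=(A(t)\nabla u,\nabla u)+\|v\|^2 .
\]
The operator $D(t)(u,v)=(iv,-iL(t)u)$ is self-adjoint for $\|\cdot\|_t$, and \eqref{eq:lin} reads $\partial_t\xi+iD\xi=(0,h)$ with $\xi=(u,u_t)$. On the positive spectral subspace of $D$ we have $v=-i\Lambda u$, and $D$ acts there as $\Lambda$ on both components.

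Let $\delta\in(0,\frac16]$, to be fixed later. From now on $\lambda$ ranges over the integer powers of $1+\delta$.

\begin{lemma}\label{lem:comm}
Let $\chi\in C_c^\infty(0,\infty)$ and $r>2$. For all $t$ and $\xi\in\E$,
\[
\sum_\lambda\big\|\big(\partial_t\chi(D(t)/\lambda)\big)\xi\big\|_t^r\le C_{\chi,\delta,r}\|\xi\|_t^r .
\]
\end{lemma}
\begin{proof}
We have $D^{-1}(u,v)=(iL^{-1}v,-iu)$. Hence $\partial_tD^{-1}=-ZD^{-1}$, where the operator $Z(u,v)=(L^{-1}(\partial_tL)u,0)$ has norm at most $C$. With $d=D/\lambda$ and $z\notin\R$ it follows that
\[
\partial_t(d-z)^{-1}=-d(d-z)^{-1}Z(d-z)^{-1}.
\]
For $z$ in a compact subset of $\{\operatorname{Re}z>0\}$ and real $s$ write
\[
\frac s{s-z}=\frac s{s-i}+\Theta_1(s),\qquad \frac1{s-z}=-\frac1z\mathbf 1_{[-1,1]}(s)+\Theta_2(s).
\]
Then $|\Theta_k(s)|\le C|\operatorname{Im}z|^{-1}\min(|s|,|s|^{-1})$. By the spectral theorem the maps $\xi\mapsto(\Theta_k(D/\lambda)\xi)_\lambda$ are bounded into $\ell^2(\E)$, with norms at most $C|\operatorname{Im}z|^{-1}$. Formula \eqref{eq:HS} gives
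\[
\partial_t\chi(d)=-\frac d{d-i}Z\chi(d)-\frac1\pi\int\bar\partial\tilde\chi(z)\Big(\Theta_1(d)Z\Theta_2(d)-\frac1z\Theta_1(d)Z\mathbf 1_{[-1,1]}(d)\Big)\,d^2z .
\]
The first two of these three terms, applied to $\xi$, are square summable in $\lambda$. For the third one let $\Pi_{\lambda'}$ be the spectral projection of $|D|$ on $(\lambda'/(1+\delta),\lambda']$. The matrix $(\Theta_1(D/\lambda)Z\Pi_{\lambda'})_{\lambda,\lambda'}$ is bounded from $\ell^2(\E)$ to $\ell^2(\E)\subset\ell^r(\E)$. The third term is its truncation to $\lambda'\le\lambda$, applied to $(\Pi_{\lambda'}\xi)_{\lambda'}$, so Lemma \ref{lem:CK} bounds it. The negative powers of $|\operatorname{Im}z|$ are absorbed by $\bar\partial\tilde\chi$.
\end{proof}

Let $\X$ be the space of curves $\xi=(u,v)\in C^1([0,T];\E)$ such that, for every $t$, $\xi(t)$ lies in the spectral subspace of $D(t)$ for the interval $[(1-\delta)\lambda,(1+\delta)\lambda]$. Its norm is
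\[
\|\xi\|_{\X}=\sup_t\|\xi\|_t+\int_0^T\|\partial_t\xi+iD\xi\|_t\,dt .
\]
At each time $u$ and $v$ are finite sums of eigenfunctions, so they are smooth in $\overline\Omega$ and vanish on $\partial\Omega$. By Lemma \ref{lem:comm}, the operator $\chi(D/\lambda)$ acts on $\X$ with norm at most $\sup|\chi|+C_{\chi,\delta}T$. Take $\chi$ with $\chi(s)=s-1$ on $[1-\delta,1+\delta]$ and $|\chi|\le2\delta$. We can then fix $T=T(\delta)\le1$ so that
\begin{equation}\label{eq:B}
D=\lambda(1+B)\ \text{ on }\X,\qquad \|B\|_{\X\to\X}\le3\delta .
\end{equation}
It is enough to prove Theorem \ref{thm:str} for this $T$, because the estimate can be iterated.

\subsection{The bilinear virial estimate.}
For a unit vector $\omega\in\R^n$ let $\nabla_{\omega^\perp}$ be the part of the gradient orthogonal to $\omega$. For $f\in H^1(\R^n;\mathbb C)$ and a cube $Q$ with the concentric dilate $5Q$ put
\[
M_Q=\int_{5Q}|f|^2,\qquad N_Q=\min_{|\omega|=1}\int_{5Q}|\nabla_{\omega^\perp}f|^2,\qquad I_R(f)=\sum_QM_QN_Q .
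\]
The sum runs over the cubes of the grid $R\mathbb Z^n$. Thus $I_R$ measures how far $f$ is from a plane wave at the scale $R$.

\begin{proposition}\label{prop:virial}
If $\delta$ is small enough, then for all $\lambda$, all $R>0$ and all $\xi=(u,v)\in\X$,
\[
\int_0^TI_R(u(t))\,dt\le CR\lambda^{-2}\|\xi\|_{\X}^4 .
\]
\end{proposition}
\begin{proof}
Let $\xi=(u,v)$ and $\xi'=(u',v')$ belong to the unit ball of $\X$. A prime always marks a quantity built from $\xi'$. In Steps 1--5 the constants do not depend on $\delta$.

\emph{Step 1: frozen derivatives.} A dot denotes the derivative along the flow $e^{-i\tau D(t)}$ at $\tau=0$, with $t$ fixed. So $\dot u=v$ and $\dot v=-Lu$. Suppose that a functional $\mathcal F(t,\xi,\xi')$ and its first derivatives are bounded by $C$ on the unit ball. The chain rule and the definition of the norm of $\X$ give
\begin{equation}\label{eq:frozen}
\Big|\int_0^T\dot{\mathcal F}\,dt\Big|\le C .
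\end{equation}
Define $e$ and $\ell$ with $v$ in place of $u_t$, and put
\[
\beta=A\nabla u,\qquad J^k=-v\cdot\beta^k,\qquad S^{jk}=\beta^j\cdot\beta^k+\ell A^{jk}.
\]
Apply \eqref{eq:e} and \eqref{eq:m} to the real and imaginary parts of the frozen flow, and multiply \eqref{eq:m} by $-A$. This gives, on $\R^n$,
\begin{equation}\label{eq:cons}
\dot e+\dv J=0,\qquad \dot J+\dv S=F,\qquad |F|\le C(e\,dx+|m|),
\end{equation}
where $m=m(t)$ is the boundary measure. For $\mathcal F=\int v\cdot(X\cdot\nabla u)$ we have $\dot{\mathcal F}=\int X\cdot dm+O(1)$. So \eqref{eq:frozen} yields $\int_0^T|m|(\R^n)\,dt\le C$. Below, $\mathcal O$ denotes any function of $t$ whose norm in $L^1(0,T)$ is at most $C$.

\emph{Step 2: the weights.} Let $d\omega$ be the uniform probability measure on the unit sphere. For $R\ge0$ let $W_R(x)$ be the mean of $|\omega\cdot x-z|$ over $\omega$ and $z\in[-R,R]$, and let $H_R=\nabla^2W_R$. Then $W_0=c|x|$, and
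\[
H_R(x)=\frac1R\int\omega\otimes\omega\,\mathbf 1_{\{|\omega\cdot x|\le R\}}\,d\omega\qquad\text{for }R>0 .
\]
Consequently
\begin{equation}\label{eq:W}
|\nabla W_R|\le1,\qquad 0\le H_R(x)\le\frac C{|x|}I,\qquad H_R(x)=\frac I{nR}\ \text{ if }|x|<R .
\end{equation}
For bounded, compactly supported real vector fields put
\[
\langle Y,Y'\rangle_R=\iint H_R(x-y)Y(x)\cdot Y'(y)\,dx\,dy,\qquad Y_\omega(s)=\int_{\omega\cdot x=s}\omega\cdot Y .
\]
Then $\langle Y,Y'\rangle_R$ is the mean over $\omega$ and $z$ of $2\int Y_\omega(s+z)Y'_\omega(s)\,ds$. Hence the formula $[Y]^2=\int_0^T\langle Y,Y\rangle_0\,dt$ defines a Hilbert seminorm, and
\begin{equation}\label{eq:CS}
\int_0^T|\langle Y,Y'\rangle_R|\,dt\le[Y][Y'].
\end{equation}

Using the tensor product of vectors in $\mathbb C=\R^2$, define
\begin{gather*}
\Psi^k(x,y)=v(x)\otimes\beta'^k(y)-\beta^k(x)\otimes v'(y),\qquad
\Gamma_R=\iint\sum_{j,k}H_R^{jk}(x-y)\,\Psi^j\cdot\Psi^k\,dx\,dy\ge0,\\
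\N^k(\xi,\xi')=v\cdot\beta'^k-\beta^k\cdot v' .
\end{gather*}
On the hyperplane $\{\omega\cdot x=s\}$ the kernel $\sum_k\omega_k\Psi^k$ defines an operator of rank at most two on $\R^2$-valued $L^2$ functions. Its trace is $\N_\omega(s)$. The square of the trace of such an operator is at most twice the square of its Hilbert--Schmidt norm. Integration in $s$, $\omega$ and $t$ gives
\begin{equation}\label{eq:trace}
[\N(\xi,\xi')]^2\le2\int_0^T\Gamma_0\,dt .
\end{equation}

\emph{Step 3: the identity.} In double integrals the unprimed quantities are evaluated at $x$ and the primed ones at $y$. Let
\[
\mathcal M=\iint\nabla W_R(x-y)\cdot(Je'-eJ')\,dx\,dy .
\]
By \eqref{eq:cons}, $\dot{\mathcal M}=\iint H_R:(Se'+eS'-2J\otimes J')+\mathcal O$. Substitute $e=|v|^2-\ell$ and denote $w=|v|^2A-S$. We obtain
\[
\dot{\mathcal M}=\Gamma_R+\iint H_R:\Big(\ell'w+\ell w'+(\ell'|v|^2-\ell|v'|^2)(A(y)-A(x))\Big)+\mathcal O .
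\]
Since $A$ is Lipschitz, \eqref{eq:W} shows that $|H_R(x-y)||A(y)-A(x)|\le C$. Therefore
\begin{equation}\label{eq:M}
\dot{\mathcal M}=\Gamma_R+\iint H_R:(\ell'w+\ell w')+\mathcal O .
\end{equation}

\emph{Step 4: the term without a sign.} We express both $\dv w$ and $\ell$ through the real bilinear form $P(\xi,\xi')=\N(\xi,-i\xi')$. Put $Y=P(\xi,\xi)$ and $Y_1=P(\xi,B\xi)$. As $\dot J=-\dot v\cdot\beta-v\cdot A\nabla v$, we have
\[
A\nabla|v|^2+\dot J=\N(\xi,\dot\xi)=P(\xi,D\xi).
\]
So by \eqref{eq:cons},
\begin{equation}\label{eq:w}
\dv w=\lambda(Y+Y_1)+|v|^2\dv A-F .
\end{equation}

Next let $\ell(\xi,\xi')=\frac12(v\cdot v'-\beta\cdot\nabla u')$. The field $\N$ vanishes on $\partial\Omega$, and $\dv\beta=\dot v$ in $\Omega$. Hence $\dv\N(\xi,\xi')=2\ell(\xi,\dot\xi')-2\ell(\dot\xi,\xi')$ on $\R^n$, that is,
\[
\dv P(\xi,\xi')=-2\ell(\xi,D\xi')-2\ell(D\xi,\xi').
\]
Let $P_k=\sum_{j=0}^k\binom kjP(B^j\xi,B^{k-j}\xi)$, and define $\ell_k$ in the same way. Then $\dv P_k=-2\lambda(2\ell_k+\ell_{k+1})$. Summing a telescoping series we get
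\begin{equation}\label{eq:l}
\ell=-\frac1{4\lambda}\dv(Y+Y_2),\qquad Y_2=\sum_{k\ge1}\big(-\tfrac12\big)^kP_k .
\end{equation}
The series converges at each time, because $B$ has norm at most $\delta$ on the finite dimensional spectral subspace. We now integrate by parts in $x$ using \eqref{eq:w}, and then in $y$ using \eqref{eq:l}:
\[
\iint H_R:w\,\ell'=-\lambda\iint\nabla W_R(x-y)\cdot(Y+Y_1)\,\ell'+\mathcal O=\tfrac14\langle Y+Y_1,Y'+Y_2'\rangle_R+\mathcal O .
\]
The other term in \eqref{eq:M} is symmetric to this one. By \eqref{eq:frozen},
\begin{equation}\label{eq:key}
\int_0^T\Big(4\Gamma_R+\langle Y+Y_1,Y'+Y_2'\rangle_R+\langle Y'+Y_1',Y+Y_2\rangle_R\Big)dt\le C .
\end{equation}

\emph{Step 5: absorption.} Let $\kappa$ be the supremum of $[\N(\xi,\xi')]$ over all $\xi,\xi'$ in the unit ball of $\X$. It is finite, since for fixed $\lambda$ these functions and their gradients are uniformly bounded. By \eqref{eq:B},
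\[
[Y_1]\le3\delta\kappa,\qquad [Y_2]\le\sum_{k\ge1}(3\delta)^k\kappa\le6\delta\kappa .
\]
Take $\xi'=\xi$ and $R=0$ in \eqref{eq:key} and drop $\Gamma_0$. This gives $[Y]\le C(1+\delta\kappa)$ for every $\xi$ in the unit ball. Return to \eqref{eq:key} with arbitrary $\xi,\xi',R$. By \eqref{eq:CS},
\[
\int_0^T\Gamma_R\,dt\le C(1+\delta\kappa)^2 .
\]
Now \eqref{eq:trace} implies $\kappa\le C(1+\delta\kappa)$. We fix $\delta$ with $C\delta\le\frac12$ and conclude that $\int_0^T\Gamma_R\,dt\le C$.

\emph{Step 6: conclusion.} Choose $\xi'=i\lambda D^{-1}\xi$. Then $\|\xi'\|_{\X}\le C$ and $v'=\lambda u$. Let $Q$ be a cube of side $R$ with $M_Q>0$. Pair $\Psi$ in the variable $y$ with the unit vector $M_Q^{-1/2}u$ of $L^2(5Q;\R^2)$. For some $V\in\R^n$ this gives
\[
\iint_{5Q\times5Q}|\Psi|^2\ge\lambda^2M_Q\int_{5Q}|A\nabla u-vV|^2 .
\]
The part of $\nabla u(x)$ orthogonal to $A(x)^{-1}V$ is at most $C|A\nabla u-vV|$. If $V\ne0$, the direction of $A(x)^{-1}V$ varies on $5Q$ by at most $C\min(R,1)\le CR^{1/2}$. So, for any $V$,
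\[
N_Q\le C\int_{5Q}|A\nabla u-vV|^2+CR\int_{5Q}|\nabla u|^2 .
\]
We multiply by $\lambda^2M_Q\le C$ and sum over $Q$. By \eqref{eq:W}, $\lambda^2I_R(u)\le CR\,\Gamma_{5\sqrt nR}+CR$. Integration in time ends the proof.
\end{proof}

\subsection{From the virial estimate to the Strichartz estimate.}
\begin{lemma}\label{lem:stop}
Assume \eqref{eq:range} and $p\le q$. There is $\epsilon>0$ such that for all $f\in H^1(\R^n;\mathbb C)$,
\[
\|\eta*f\|_{L^q}^p\le C\|f\|^{p-4}\sum_{R=1,2,4,\dots}R^{-1-\epsilon}I_R(f).
\]
\end{lemma}
\begin{proof}
Put $g=\eta*f$ and $r=2q/p\ge2$. Let $Q$ be a grid cube of side $R$, and let $\omega$ realize the minimum in $N_Q$. Let $k_\rho$ be the convolution of $\eta$ with the uniform probability measure on the disc $\{y\perp\omega,\ |y|\le\rho\}$. Then
\[
\|k_\rho\|_{L^1}=1,\qquad \|k_\rho\|_{L^\infty}\le C(1+\rho)^{1-n},\qquad |\partial_\rho(k_\rho*f)|\le k_\rho*|\nabla_{\omega^\perp}f| .
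\]
For $\rho\le R$ the values of these convolutions on $Q$ depend only on $f|_{5Q}$. Denote $a_Q=R^{-(n-1)/2}M_Q^{1/2}$. The Young inequality gives $|k_R*f|\le C_0a_Q$ on $Q$, and
\[
\|g-k_R*f\|_{L^r(Q)}\le CN_Q^{1/2}\int_0^R(1+\rho)^{-(n-1)(\frac12-\frac1r)}d\rho\le CR^{s+\epsilon}N_Q^{1/2}.
\]
Here $s=\max\{0,1-(n-1)(\frac12-\frac1r)\}$ and $\epsilon>0$ is arbitrary. We enlarge $C_0$ so that $|g|\le C_0a_Q$ on the cubes of side one.

If $g(x)\neq0$, assign to $x$ the smallest dyadic cube $Q\ni x$ of side $R\ge1$ with $|g(x)|>2C_0a_Q$. It exists because $a_Q\to0$ as $R\to\infty$, and its side is at least two. By minimality $|g(x)|\le Ca_Q$. We also have $|g(x)|\le2|g(x)-k_R*f(x)|$. So on the set $E_Q$ of points assigned to $Q$ we have $|g|^q\le Ca_Q^{q-r}|g-k_R*f|^r$, and
\[
\Big(\int_{E_Q}|g|^q\Big)^{p/q}\le CR^{2s+2\epsilon-\frac{(n-1)(p-2)}2}M_Q^{\frac p2-1}N_Q .
\]
The exponent of $R$ equals
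\[
2\epsilon+\max\Big\{2-p(n-1)\Big(\frac12-\frac1q\Big),\ -\frac{(n-1)(p-2)}2\Big\}.
\]
By \eqref{eq:range} both numbers in the braces are less than $-1$; note that $p>6$ if $n=2$. So the exponent is at most $-1-\epsilon$ for small $\epsilon$. We sum over $Q$ and $R$, using $p/q\le1$ and $M_Q^{p/2-2}\le\|f\|^{p-4}$.
\end{proof}

\begin{proposition}\label{prop:band}
Under \eqref{eq:range}, every $\xi=(u,v)\in\X$ satisfies $\|u\|_{L^p(0,T;L^q)}\le C\lambda^{\gamma-1}\|\xi\|_{\X}$.
\end{proposition}
\begin{proof}
Let first $p\le q$ and $\|\xi\|_{\X}\le1$, so that $\|u\|\le C/\lambda$. Let $r=\theta/\lambda$ with $\theta\in(0,1)$. Lemma \ref{lem:stop}, rescaled, reads
\[
\|\eta_r*u\|_{L^q}^p\le Cr^{1-p\gamma}\|u\|^{p-4}\sum_RR^{-1-\epsilon}I_{rR}(u).
\]
By Proposition \ref{prop:virial}, $\|\eta_r*u\|_{L^p(L^q)}\le C_\theta\lambda^{\gamma-1}$.

It remains to remove the mollifier. The operator $(1-\eta_r*)(1+\lambda^{-2}L)^{-1}$ has norm at most $C\theta$ on $L^2$, because $\|\nabla(1+\lambda^{-2}L)^{-1}\|\le C\lambda$. By the maximum principle it has norm at most $2$ on $L^\infty$. Interpolation gives
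\[
\|u-\eta_r*u\|_{L^q}\le C\theta^{2/q}\|(1+\lambda^{-2}L)u\|_{L^q}.
\]
The function $(1+\lambda^{-2}L)u$ is the first component of $(1+\lambda^{-2}D^2)\xi$, whose norm in $\X$ is at most $C$. So the supremum $U$ of $\|u\|_{L^p(L^q)}$ over the unit ball of $\X$, which is finite, satisfies $U\le C_\theta\lambda^{\gamma-1}+C\theta^{2/q}U$. A small $\theta$ gives the assertion.

If $q<p$, then $(\frac1p,\frac1q)$ lies on a segment joining $(0,\frac12)$ to a point $(\frac1{p_0},\frac1{p_0})$. The last two inequalities of \eqref{eq:range} are homogeneous in $(\frac1p,\frac12-\frac1q)$, so they hold for $(p_0,p_0)$, and they imply $p_0>4$. The H\"older inequality and $\|u\|\le C/\lambda$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:str}]
We may assume that $u$ is real and smooth. Take $\chi_0\in C_c^\infty(1-\delta,1+\delta)$ with $\sum_\lambda\chi_0(s/\lambda)=1$ for $s>0$, and let $\chi(s)=s^{1-\gamma}\chi_0(s)$. Put $\xi=(u,u_t)$ and $\xi_\lambda=(u_\lambda,v_\lambda)=\chi(D/\lambda)\xi$. Then
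\[
\Lambda^{1-\gamma}u=2\operatorname{Re}\sum_\lambda\lambda^{1-\gamma}u_\lambda,\qquad
\partial_t\xi_\lambda+iD\xi_\lambda=\chi(D/\lambda)(0,h)+\big(\partial_t\chi(D/\lambda)\big)\xi .
\]
Fix $2<r<\min(p,q)$. The energy estimates for $\xi$ and $\xi_\lambda$, Lemma \ref{lem:comm} and the Minkowski inequality show that $(\sum_\lambda\|\xi_\lambda\|_{\X}^r)^{1/r}$ is bounded by the right-hand side of \eqref{eq:str}. For small $\epsilon>0$ the pairs $(p,q_\pm)$ with $1/q_\pm=1/q\pm\epsilon$ satisfy \eqref{eq:range}. By Proposition \ref{prop:band},
\[
\lambda^{\pm n\epsilon}\|\lambda^{1-\gamma}u_\lambda\|_{L^p(L^{q_\pm})}\le C\|\xi_\lambda\|_{\X}.
\]
We apply \eqref{eq:J} at each time and take the norm of $L^p(0,T)$. Since $r\le p$, the Minkowski inequality gives \eqref{eq:str}.
\end{proof}

\subsection{Optimality of the range.}
The next example is a version of the one in \cite{ST}.
\begin{proposition}\label{prop:sharp}
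Let $2\le p,q<\infty$. If \eqref{eq:str} holds with one constant for all time-independent $A$ which satisfy \textup{(H1)} with $K_0=2$, then $\frac3p+\frac{n-1}q\le\frac{n-1}2$.
\end{proposition}
\begin{proof}
Let $0\in\Omega$, $x=(x',x_n)$, and $b=\lambda^{1/3-\epsilon}$ with large $\lambda$. Take $A=\operatorname{diag}(1,\dots,1,a)$ with $a=1+\min(b^2|x'|^2,b^{-2})$. For a nonzero $\phi\in C_c^\infty(1,2)$ put
\[
u=\int\phi(k/\lambda)\exp\Big(ikx_n-it\sqrt{k^2+(n-1)bk}-\tfrac12bk|x'|^2\Big)dk .
\]
This function solves the homogeneous equation for $|x'|<b^{-2}$. Outside this set it is $O(\lambda^{-\infty})$ together with its derivatives. The square root equals $k+(n-1)b/2$ up to a symbol of size $b^2/\lambda\le1$. So $u(t)$ decays rapidly away from a box centered at $(0,t)$, of volume $V=\lambda^{-1}(b\lambda)^{-(n-1)/2}$. After a fixed cutoff, $u$ solves \eqref{eq:lin} on a fixed short time interval with $h=O(\lambda^{-\infty})$.

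We have $\|\Lambda u\|\ge c\lambda\|u\|$ and $\|\Lambda^2u\|\le C\lambda^2\|u\|$. Hence a fixed part of the spectral measure of $u$ lies in $[c\lambda,C\lambda]$, and
\[
c\lambda^{1-\gamma}\|u\|^2\le(\Lambda^{1-\gamma}u,u)\le CV^{\frac12-\frac1q}\|u\|\,\|\Lambda^{1-\gamma}u\|_{L^q}.
\]
Thus \eqref{eq:str} forces $\lambda^\gamma\ge cV^{\frac1q-\frac12}$. Let $\lambda\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Shatah--Struwe solutions and their a priori estimates.}\label{sec:non}
From now on $n=3$. We consider the problem
\begin{equation}\label{eq:quintic}
u_{tt}-\dv(A(t,x)\nabla u)+g(u)=h,\qquad u|_{\partial\Omega}=0,
\end{equation}
where $g\in C^1(\R)$ and $G(u)=\int_0^ug$ satisfy
\begin{equation}\label{eq:g}
|g'(u)|\le C(1+u^4),\qquad G(u)\ge cu^6,\qquad 4G(u)-ug(u)\le C .
\end{equation}
The model case is $g(u)=u^5$.

\begin{theorem}\label{thm:quintic}
Assume \textup{(H1)} and \eqref{eq:g}. For all $T>0$, data in $\E$ and $h\in L^1(0,T;L^2)$, problem \eqref{eq:quintic} has a unique Shatah--Struwe solution on $[0,T]$. If $\|(u,u_t)(0)\|_{\E}+\|h\|_{L^1(0,T;L^2)}\le E$, then
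\begin{equation}\label{eq:e2s}
\|(u,u_t)\|_{C([0,T];\E)}+\|u\|_{L^4(0,T;L^{12})}\le C(E,T,\Omega,K_0,g).
\end{equation}
The solution depends on the data in a Lipschitz way on bounded sets.
\end{theorem}

By \eqref{eq:412}, the usual contraction argument in $L^5(L^{10})$ gives a local solution, which continues as long as this norm is finite. Uniqueness, and the Lipschitz dependence once \eqref{eq:e2s} is known, follow from the Gronwall lemma and
\begin{equation}\label{eq:diff}
\|g(u)-g(\tilde u)\|\le C\big(1+\|u\|_{L^{12}}^4+\|\tilde u\|_{L^{12}}^4\big)\|\nabla(u-\tilde u)\| .
\end{equation}
It remains to prove \eqref{eq:e2s} as an a priori bound. Until the end of this section $u$ is a solution on $[0,T]$, and the constants may depend on $E$.

Since $g(u)\in L^1(L^2)$, we have $\nabla_{t,x}G(u)=g(u)\nabla_{t,x}u$. So Lemma \ref{lem:laws} remains true for \eqref{eq:quintic} with
\[
e=\tfrac12(u_t^2+A\nabla u\cdot\nabla u)+G(u),\qquad \ell=u_t^2-e .
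\]
Denote the right-hand sides of \eqref{eq:e} and \eqref{eq:m} by $\mu_0$ and $\mu$. The Gronwall lemma bounds $\int e\,dx$. Testing \eqref{eq:m} with $X$ then shows that the masses of $\mu_0$ and $\mu$ are at most $C$, and that these measures do not charge any time slice. These bounds do not involve the Strichartz norm.

\subsection{An estimate in cones.}
The light cones of a Lipschitz metric are not regular, so we use slightly wider, spacelike ones. For a vertex $(t_0,x_0)$ and $K\ge1$ let
\[
\mathcal C^\pm_K(t_0,x_0)=\big\{(t_0\pm t,x):\ 0<t\le1/K,\ |A(t_0,x_0)^{-1/2}(x-x_0)|<t+Kt^2\big\}.
\]
Consider a forward cone. After an affine change of variables its vertex is the origin and $A(0,0)=I$. Put $\varrho=t+Kt^2$, $r=|x|$ and $\omega=x/r$. For $r\le3t$ we have $|A-I|\le Ct$, with $C$ independent of $K$. Hence there is $K_1=K_1(K_0)$ such that for $K\ge K_1$ and $r\le3t$,
\begin{equation}\label{eq:flux}
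\varrho'e+u_tA\nabla u\cdot\omega\ge\tfrac12(u_t+u_r)^2+G(u)+te .
\end{equation}
The left-hand side is the density of the energy flux into the cone.

\begin{lemma}\label{lem:cone}
Let $K\ge K_1$ and $T\le1/K$. For every cone $\mathcal C_K^\pm$ with vertex in $[0,T]\times\R^3$ there is a nondecreasing function $\Phi$, $0\le\Phi\le C$, with the following property. If $0<a\le b/2$ and the section $\Sigma_b$ of the cone at the height $b$ lies in $[0,T]\times\R^3$, then
\[
\int_{\Sigma_b}u^6\,dx\le C\Big(\frac ab+\big(\Phi(b)-\Phi(a)\big)^{1/3}\Big).
\]
\end{lemma}
\begin{proof}
By time reversal it suffices to treat the normalized forward cone. Let
\[
\Phi(t)=\int_{\Sigma_t}e\,dx+(2|\mu_0|+|\mu|)\big((0,t)\times\R^3\big)+\int_0^t(1+\|h\|)\,ds,\qquad \phi=\Phi(b)-\Phi(a).
\]
We use the divergence theorem on the part of the cone between the heights $a$ and $b$, whose mantle is denoted by $M$. By the Fubini theorem this is legitimate for almost every small time translate of the cone. The final inequality and the monotonicity of $\Phi$ pass to the limit, because $(u,u_t)\in C([0,T];\E)$.

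By \eqref{eq:e} and \eqref{eq:flux}, $\Phi$ is nondecreasing, $\phi\ge b/2$, and
\begin{equation}\label{eq:mantle}
\int_M\big((u_t+u_r)^2+u^6+te\big)\le C\phi,\qquad\text{whence}\quad \int_Mu^2\le Cb^2\phi^{1/3}.
\end{equation}
Put $Z=te+u_t(x\cdot\nabla u+u)$ and $Y=(tu_t+x\cdot\nabla u+u)A\nabla u+\ell x$. From \eqref{eq:e}, \eqref{eq:m} and the equation multiplied by $u$,
\[
\partial_tZ-\dv Y=4G(u)-ug(u)+t\mu_0+x\cdot\mu+hu .
\]
As $\|u\|_{L^2(\Sigma_t)}\le Ct$, the integral of the right-hand side is at most $Cb\phi$, and $|\int_{\Sigma_a}Z|\le Ca$. On $M$ we have
\[
\varrho'Z+Y\cdot\omega=t(u_t+u_r)^2+u(u_t+u_r)+O(t^2e+t|u|\sqrt e).
\]
By \eqref{eq:mantle} the integral of this expression is at most $Cb\phi^{1/3}$. Thus
\[
\int_{\Sigma_b}Z\le Ca+Cb\phi^{1/3}.
\]

On $\Sigma_b$ we use $|u_t(ru_r+u)|\le\frac\varrho2\big(u_t^2+(u_r+u/r)^2\big)$ and the identity
\[
\int_{\Sigma_b}(u_r+u/r)^2=\int_{\Sigma_b}u_r^2+\frac1\varrho\int_{\partial\Sigma_b}u^2 .
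\]
They give
\[
\int_{\Sigma_b}Z\ge\varrho\int_{\Sigma_b}G(u)-\frac12\int_{\partial\Sigma_b}u^2-Cb^2 .
\]
The derivative of $u$ along the generators of $M$ is $u_t+\varrho'u_r$, and its square has integral at most $C\phi$ by \eqref{eq:mantle}. The one-dimensional trace inequality on the generators over $(b/2,b)$ therefore yields
\[
\int_{\partial\Sigma_b}u^2\le Cb\phi+\frac Cb\int_Mu^2\le Cb\phi^{1/3}.
\]
We combine these estimates and divide by $b$.
\end{proof}

\subsection{Concentration.}
\begin{lemma}\label{lem:conc}
Let $I\subset[0,T]$ be an interval with $|I|\le1$ and $\|u\|_{L^5(I;L^{10})}=1$. There exist $s>0$, a ball $B$ of diameter $s/\sqrt{K_0}$, and times $t^-<t^0<t^+$ in $I$ such that
\[
2s\le|t^\pm-t^0|\le Cs,\qquad \int_Bu(t)^6\,dx\ge c\quad\text{for }t\in\{t^-,t^0,t^+\}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:412}, $\|u\|_{L^4(I;L^{12})}\le C$. Suppose that $|\eta_r*u|\le\epsilon r^{-1/2}$ on $I\times\R^3$ for all $r\le|I|$. We follow Hedberg's proof of the Sobolev inequality. Almost everywhere $|u-\eta_r*u|\le Cr\,\mathrm M|\nabla u|$, where $\mathrm M$ is the maximal function. On the set where $|u|\ge2\epsilon|I|^{-1/2}$ choose $r=(2\epsilon/|u|)^2$. This gives $|u|^3\le C\epsilon^2\mathrm M|\nabla u|$, so at each time the $L^6$ norm of $u$ on this set is at most $C\epsilon^{2/3}$. On its complement $\|u\|_{L^{10}}^5\le C\epsilon^2/|I|$. Hence $1\le C\epsilon^{2/3}+C\epsilon^2$, which is false for a small fixed $\epsilon$.

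So $|\eta_r*u(t,x)|>\epsilon r^{-1/2}$ for some $t\in I$, $x$ and $r\le|I|$. Since $|\partial_t\eta_r*u|\le Cr^{-3/2}$, half of this bound persists on a subinterval of $I$ of length $cr$. For $t$ in this subinterval the H\"older inequality and $\|u\|_{L^6}\le C$ show that the set
\[
E_t=\{y\in B(x,r):\ |u(t,y)|\ge\epsilon r^{-1/2}/4\}
\]
has measure at least $c_1|B(x,r)|$. Take $k=\lceil3/c_1\rceil$ equally spaced times spanning the subinterval, and call the spacing $2s$. The measures of the corresponding sets $E_t$ add up to at least $3|B(x,r)|$. So three of them have an intersection of measure at least $cr^3$. As $s\ge cr$, some ball of diameter $s/\sqrt{K_0}$ contains a fixed part of this intersection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quintic}]
We may assume $T\le1/K_2$, where $K_2=K_2(K_0)\ge K_1$ is chosen below. Suppose that $[0,T]$ contains $N$ consecutive intervals, on each of which the $L^5(L^{10})$ norm of $u$ equals one. It suffices to bound $N$, for then \eqref{eq:412} gives \eqref{eq:e2s}.

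Lemma \ref{lem:conc} provides $s_j$, $t_j^0$, $t_j^\pm$ and balls $B_j$ with centers $x_j$. The cone $\mathcal C_j=\mathcal C^+_{K_1}(t_j^0-s_j,x_j)$ contains $\{t_j^0\}\times B_j$. Call $i<j$ \emph{linked} if $\{t_j^0\}\times B_j$ meets $\mathcal C_i$. By the Ramsey theorem it is enough to bound the size of a family of indices in which no pair is linked, and of a family in which every pair is linked.

\emph{No pair is linked.} Number the family consecutively. Let $E_j(t)$ be the energy at time $t\ge t_j^0$ outside $\mathcal C_1\cup\dots\cup\mathcal C_j$. Test \eqref{eq:e} with products of cutoffs which approximate the indicators of the complements of these cones. By \eqref{eq:flux}, $E_j$ can increase only by the mass of $\mu_0$. At time $t^0_{j+1}$ the ball $B_{j+1}$ lies outside the first $j$ cones and inside the next one. Hence
\[
E_{j+1}(t^0_{j+1})\le E_j(t_j^0)+|\mu_0|\big((t_j^0,t_{j+1}^0)\times\R^3\big)-c .
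\]
Summation in $j$ bounds the size of the family.

\emph{Every pair is linked.} Let $i<j$. The diameters of $B_i$ and $B_j$ are at most $s_i$ and $s_j$ in each of the norms $|A^{-1/2}\cdot|$. The norms taken at the two vertices below agree up to a factor $1+O(t_j^0-t_i^0)$, since $|x_i-x_j|+s_i+s_j\le C(K_0)(t_j^0-t_i^0)$. So, for $K_2$ large enough,
\[
\{t_j^+\}\times B_j\subset\mathcal C^+_{K_2}(t_i^0-s_i,x_i),\qquad \{t_i^-\}\times B_i\subset\mathcal C^-_{K_2}(t_j^0+s_j,x_j).
\]
In both cases the height of the ball in the cone is comparable to $t_j^0-t_i^0$.

Fix $k$ and $\theta\in(0,\frac12)$. If the family is large enough, apply Lemma \ref{lem:lac} to the times $t_j^0$. We obtain one cone, forward or backward, and heights $b_1,\dots,b_k$ with $b_{l+1}\le\theta b_l$ and $\int_{\Sigma_{b_l}}u^6\ge c$. For a small fixed $\theta$, Lemma \ref{lem:cone} gives $\Phi(b_l)-\Phi(b_{l+1})\ge c'$ for all $l<k$. Since $0\le\Phi\le C$, this bounds $k$, and hence the size of the family.
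\end{proof}

\section{Existence and convergence of non-autonomous attractors.}\label{sec:attr}
In this section $A=A(x)$, (H1)--(H4) hold, and $\E$ carries the norm $\|\cdot\|_t$, which no longer depends on $t$. We consider \eqref{eq:damped} with any symbol $\sigma\in\mathcal H(f_\varepsilon)$ in place of $f_\varepsilon$, and write $\xi=(u,u_t)$.

\begin{proposition}\label{prop:diss}
For all data in $\E$ there is a unique global Shatah--Struwe solution. Uniformly in $\varepsilon\in[0,1]$ and $\sigma\in\mathcal H(f_\varepsilon)$,
\[
\|\xi(t)\|_{\E}^2\le C(1+\|\xi(0)\|_{\E}^6)e^{-t/2}+C,
\]
and $\|u\|_{L^4(t,t+1;L^{12})}$ is bounded in terms of $\|\xi(t)\|_{\E}$.
\end{proposition}
\begin{proof}
The local theory is the same as in Section \ref{sec:non}. Let
\[
\mathcal V=\tfrac12\|\xi\|_{\E}^2-\int_\Omega F_0(u)+\tfrac12(u,u_t)+\tfrac14\|u\|^2\ge\tfrac14\|\xi\|_{\E}^2-C .
\]
Testing the equation with $u_t+u/2$ we obtain
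\begin{equation}\label{eq:V}
\mathcal V'+\mathcal V=\int_\Omega\big(\tfrac12uf_0(u)-F_0(u)\big)+\tfrac12(u,u_t)+\tfrac14\|u\|^2+\big(\sigma(t,u)-f_0(u),u_t+\tfrac12u\big).
\end{equation}
By (H4) the first integrand is at most $C-cu^6$. Together with (H3) this gives $\mathcal V'+\frac12\mathcal V\le C$, and the first estimate follows.

Let $G=\zeta u^6-(1-\zeta)F_0$, where $\zeta\in C_c^\infty(\R;[0,1])$ equals one on a large interval around zero. Then $g=G'$ satisfies \eqref{eq:g}, and $\sigma+g$ is uniformly bounded. So $u$ solves \eqref{eq:quintic} with $h=\sigma(t,u)+g(u)-u_t$, which is bounded in $L^\infty(L^2)$. Estimate \eqref{eq:e2s} gives the Strichartz bound and the global existence.
\end{proof}

The solution maps $\varphi(t,\sigma):\xi(0)\mapsto\xi(t)$ form a cocycle over $\theta_t$. They are continuous in the data and the symbol by \eqref{eq:diff}, (H3) and dominated convergence. Let $\mathcal A(\sigma)$ be the set of values $\xi(0)$ of all Shatah--Struwe solutions with symbol $\sigma$ which are defined on $\R$ and bounded in $\E$, and let
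\[
\mathcal A_\varepsilon=\bigcup_{\sigma\in\mathcal H(f_\varepsilon)}\mathcal A(\sigma).
\]
By Proposition \ref{prop:diss} all these solutions stay in one ball of $\E$. The next lemma uses the energy method of Ball \cite{Ball}.

\begin{lemma}\label{lem:comp}
Let either $\varepsilon_k=\varepsilon$ for all $k$, or $\varepsilon_k\to\varepsilon=0$. Let $\xi^k$ be solutions on $[-t_k,\infty)$ with symbols $\sigma_k\in\mathcal H(f_{\varepsilon_k})$, where $t_k\to\infty$ and the data $\xi^k(-t_k)$ are bounded. Then, for a subsequence, $\sigma_k\to\sigma\in\mathcal H(f_\varepsilon)$ locally uniformly, and $\xi^k(0)$ converges strongly in $\E$ to a point of $\mathcal A(\sigma)$.
\end{lemma}
\begin{proof}
The convergence of the symbols follows from the compactness of the hull in the first case, and from (H2) and (H3) in the second. By Proposition \ref{prop:diss} we may assume that $u^k\to u$ in $C_{loc}(\R;L^2)$ and almost everywhere, and that $\xi^k(t)\to\xi(t)$ weakly for every $t$. The terms $\sigma_k(t,u^k)$ are bounded in $L^\infty(L^{6/5})$ and converge almost everywhere, so $u$ is a bounded weak solution on $\R$. It inherits the uniform bound in $L^4(t,t+1;L^{12})$. Thus $\xi(0)\in\mathcal A(\sigma)$, and $u$ satisfies \eqref{eq:V}.

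Multiply \eqref{eq:V} for $u^k$ by $e^t$ and integrate over $(-t_k,0)$. The first integrand on the right is bounded above, so the Fatou lemma applies to it. The other terms converge. Comparison with the same identity for $u$ gives $\limsup\mathcal V(\xi^k(0))\le\mathcal V(\xi(0))$. Since $F_0$ is bounded above, another use of the Fatou lemma yields $\limsup\|\xi^k(0)\|_{\E}\le\|\xi(0)\|_{\E}$. So the convergence is strong.
\end{proof}

Below, $\operatorname{dist}$ is the Hausdorff semidistance in $\E$.
\begin{theorem}\label{thm:attr}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, let $A=A(x)$, and assume \textup{(H1)--(H4)}.
\begin{itemize}
\item[(i)] $\{\mathcal A(\sigma)\}_{\sigma\in\mathcal H(f_\varepsilon)}$ is a cocycle attractor: its sets are nonempty and compact, $\varphi(t,\sigma)\mathcal A(\sigma)=\mathcal A(\theta_t\sigma)$, and $\operatorname{dist}(\varphi(t,\theta_{-t}\sigma)\mathcal B,\mathcal A(\sigma))\to0$ as $t\to\infty$ for every bounded $\mathcal B\subset\E$. In particular $t\mapsto\mathcal A(\theta_tf_\varepsilon)$ is the pullback attractor of \eqref{eq:damped}.
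\item[(ii)] $\mathcal A_\varepsilon$ is the uniform attractor, that is, the smallest compact set which attracts bounded sets uniformly in $\sigma\in\mathcal H(f_\varepsilon)$. The set $\mathcal A_0$ is the global attractor of the autonomous problem.
\item[(iii)] $\operatorname{dist}(\mathcal A_\varepsilon,\mathcal A_0)\to0$ as $\varepsilon\to0$.
\end{itemize}
\end{theorem}
\begin{proof}
Invariance follows from the definition and uniqueness. Lemma \ref{lem:comp} with $\sigma_k=\sigma$ shows that $\mathcal A(\sigma)$ is nonempty and pullback attracting. With arbitrary $\sigma_k\in\mathcal H(f_\varepsilon)$ it shows that $\mathcal A_\varepsilon$ is uniformly attracting, because the hull is translation invariant. Applied to bounded solutions on $\R$, the lemma gives the compactness of these sets when $\varepsilon_k=\varepsilon$, and assertion (iii) when $\varepsilon_k\to0$. Finally, for every $t>0$ each point of $\mathcal A_\varepsilon$ has the form $\varphi(t,\theta_{-t}\sigma)\xi(-t)$ with $\xi(-t)$ in a fixed ball. So it belongs to every closed uniformly attracting set.
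\end{proof}

\section{Appendix.}
\subsection{Functional calculus and interpolation.}
Every $\chi\in C_c^\infty(0,\infty)$ has an extension $\tilde\chi\in C_c^\infty(\{\operatorname{Re}z>0\})$ with $|\bar\partial\tilde\chi|\le C_k|\operatorname{Im}z|^k$ for all $k$. For a self-adjoint operator $d$ the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS} reads
\begin{equation}\label{eq:HS}
\chi(d)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde\chi(z)(d-z)^{-1}\,d^2z .
\end{equation}

\begin{lemma}[Christ and Kiselev \cite{CK}]\label{lem:CK}
Let $H$ be a Hilbert space and $r>2$. If a matrix $(T_{jk})_{j,k\in\mathbb Z}$ of operators on $H$ maps $\ell^2(H)$ to $\ell^r(H)$ with norm $M$, then its truncation to $k\le j$ has norm at most $C_rM$.
\end{lemma}

Let $1/q_\pm=1/q\pm\epsilon\in(0,1)$ and $1\le r\le q$. Then $(L^{q_+},L^{q_-})_{1/2,r}=L^{q,r}\subset L^q$. The discrete $J$-method \cite[Chapters 3 and 5]{BL} gives, for $\lambda$ in a geometric progression,
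\begin{equation}\label{eq:J}
\Big\|\sum_\lambda f_\lambda\Big\|_{L^q}\le C\Big(\sum_\lambda\sum_\pm\big(\lambda^{\pm n\epsilon}\|f_\lambda\|_{L^{q_\pm}}\big)^r\Big)^{1/r}.
\end{equation}

\subsection{Lacunary subsets.}
\begin{lemma}\label{lem:lac}
Given $k\in\mathbb N$ and $\theta\in(0,1)$, every sufficiently large finite subset of $\R$ contains a point $t_*$ and points $t_1,\dots,t_k$, strictly on one side of it, with $|t_{l+1}-t_*|\le\theta|t_l-t_*|$.
\end{lemma}
\begin{proof}
Divide the convex hull of the set into $\lceil4/\theta\rceil$ equal intervals, and keep the points in the most populated one. Record an endpoint of the hull whose distance from this interval is at least a quarter of the length of the hull. Repeat this $2k$ times, and let $t_*$ be a surviving point. The distances from the recorded points to $t_*$ decrease by a factor $\theta$ at each step, and $k$ of these points lie on one side of $t_*$.
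\end{proof}

\begin{thebibliography}{99}
\bibitem{ACH} J. Arrieta, A. N. Carvalho, J. K. Hale, \emph{A damped hyperbolic equation with critical exponent}, Comm. Partial Differential Equations 17 (1992).
\bibitem{Ball} J. M. Ball, \emph{Global attractors for damped semilinear wave equations}, Discrete Contin. Dyn. Syst. 10 (2004).
\bibitem{BK} J. Bana\'skiewicz, P. Kalita, \emph{Convergence of non-autonomous attractors for subquintic weakly damped wave equation}, arXiv preprint (2021).
\bibitem{BL} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.
\bibitem{BSS} M. D. Blair, H. F. Smith, C. D. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{BLP} N. Burq, G. Lebeau, F. Planchon, \emph{Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. 21 (2008).
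\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{DS} M. Dimassi, J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.
\bibitem{Do} B. Dodson, \emph{Spacetime integral bounds for the energy-critical nonlinear wave equation}, arXiv:2010.07771.
\bibitem{FM} D. Frey, Y. Mesfun, \emph{Global Strichartz estimates for wave equations with time-dependent structured Lipschitz coefficients}, arXiv:2606.25805.
\bibitem{IM} S. Ibrahim, M. Majdoub, \emph{Solutions globales de l'\'equation des ondes semi-lin\'eaire critique \`a coefficients variables}, Bull. Soc. Math. France 131 (2003).
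\bibitem{KSZ} V. Kalantarov, A. Savostianov, S. Zelik, \emph{Attractors for damped quintic wave equations in bounded domains}, Ann. Henri Poincar\'e 17 (2016).
\bibitem{KST1} H. Koch, H. F. Smith, D. Tataru, \emph{Subcritical $L^p$ bounds on spectral clusters for Lipschitz metrics}, Math. Res. Lett. 15 (2008).
\bibitem{KST2} H. Koch, H. F. Smith, D. Tataru, \emph{Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics}, Amer. J. Math. 136 (2014).
\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972.
\bibitem{Na} K. Nakanishi, \emph{Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power}, Int. Math. Res. Not. (1999).
\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{SZ} A. Savostianov, S. Zelik, \emph{Uniform attractors for measure-driven quintic wave equation with periodic boundary conditions}, arXiv:1810.03149.
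\bibitem{SS} J. Shatah, M. Struwe, \emph{Well-posedness in the energy space for semilinear wave equations with critical growth}, Int. Math. Res. Not. (1994).
\bibitem{Sm} H. F. Smith, \emph{A parametrix construction for wave equations with $C^{1,1}$ coefficients}, Ann. Inst. Fourier 48 (1998).
\bibitem{ST} H. F. Smith, D. Tataru, \emph{Sharp counterexamples for Strichartz estimates for low regularity metrics}, Math. Res. Lett. 9 (2002).
\bibitem{Tao} T. Tao, \emph{Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions}, Dyn. Partial Differ. Equ. 3 (2006).
\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).
\bibitem{Ve} G. Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. 59 (1984).
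\end{thebibliography}
\end{document}
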